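# ASYMPTOTIC ENUMERATION OF PLANE CURVES OF FIXED AND GROWING GENUS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_{g,d}$ be the number of irreducible plane curves of degree $d$ and genus $g$ through $3d-1+g$ general points. We prove in every genus the asymptotic formula for $N_{g,d}$ conjectured by Di Francesco and Itzykson, and we identify its constant. We extend it uniformly to $g\le\varepsilon d$. In that range, the fixed genus formula remains valid exactly when $g=o(d^{1/3})$. The uniformity comes from the tail calculus of Barbe and McCormick, carried over to sequences of factorial growth.

**AMS 2020 Subject Classifications:** Primary: 14N10, 41A60. Secondary: 05A16, 14N35, 53D45.

**Keywords:** Gromov–Witten invariants, large genus, convolution, Laplace character, renewal equation, random weights.

**Contents**

1. Introduction
2. Main result
3. Implementing the formula
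4. Proof in the case of a point
5. Removing the restriction on the target
6. Returning to the coefficients

## 1. Introduction.

This paper estimates the number of plane curves when the degree is large and the genus may be large too. The first subsection presents the problem and its history. The second explains what heavy tailed convolutions have to do with it.

### 1.1. Background.

Let $N_{g,d}$ count the irreducible curves of degree $d$ and geometric genus $g$ through $3d-1+g$ general points of the complex projective plane. These numbers are the Gromov–Witten invariants of the plane (see Vakil, 2000). Set
$$n_{g,d}=\frac{N_{g,d}}{(3d-1+g)!},\qquad \Phi_g(x)=\sum_{d\ge1}n_{g,d}\,e^{dx}.$$

Kontsevich's recursion computes them in genus $0$ (Kontsevich and Manin, 1994), and that of Caporaso and Harris (1998) does so in any genus. Their size is harder to see. Di Francesco and Itzykson (1995) conjectured that
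$$n_{g,d}\sim a_g\,e^{-dx_0}\,d^{(5g-7)/2},\qquad d\to\infty, \tag{1.1.1}$$
with $a_g$ positive and $x_0$ independent of $g$. This is known in genus $0$ and $1$; see Guo and Tian (2016) and Zinger (2016). Guzzetti (2005) studied the singular point $x_0$ in canonical coordinates. We know of no earlier proof for $g\ge2$, and of no asymptotic equivalent when $g$ is proportional to $d$.

More is known for related problems. Manin and Zograf (2000) proved the analogue of (1.1.1) for Weil–Petersson volumes, and our identification of $a_g$ follows their idea. Large genus results for intersection numbers are due to Mirzakhani and Zograf (2015), Aggarwal (2021), Guo, Yang and Zagier (2026), Liu and Xu (2026), and Wang et al. (2026). For maps whose size and genus grow together, see Budzinski and Louf (2021) and Elvey Price et al. (2025). For general spectral curves, Borot, Eynard and Giacchetto (2025) proved upper bounds of order $(2g)!\,C^g$. The precise form of large genus behavior obtained below is the one predicted for matrix models by Mariño, Schiappa and Weiss (2008).

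### 1.2. Outline and heuristics.

Barbe and McCormick (2004) expand the tail of an infinite convolution as a sum over the factor which is large. The other factors act on that one through a truncated average of translations, which they call a Laplace character. Their remainder is uniform in the weights. It can therefore be integrated when the weights are random, and this leads to expansions for compound sums and renewal equations.

The genus expansions we meet have coefficients of size $k!\rho^k$. For such a sequence, a translation of the index gains a factor $1/k$, as a derivative does for a regularly varying tail. We use their scheme at two levels.

First, the derivatives of the genus $g$ potential of a point are read off a renewal sequence of operators, whose steps are the coefficients of the Airy series. One step is large, and this determines the potential asymptotically.

Second, Givental's formula writes the potential of the plane as $\log E\exp\sum P_k\hbar^k$, where the $P_k$ are built from potentials of a point with Gaussian weights. One $P_k$ is large, and the uniform remainder lets us take the expectation.

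For fixed scalar series of factorial growth, such a calculus is due to Bender (1975) and Borinsky (2018). Here we need operator coefficients, random coefficients and uniformity. Formula (1.1.1) alone needs only the local analysis of subsection 2.2 and Givental's formula. The tail calculus is what allows the genus to grow.

Throughout, $C$ and $c$ are positive constants which may change from line to line. They never depend on $g$, $d$ or a running index.

## 2. Main result.

We first set up the tail calculus, then define the quantities which enter the theorem, and then state it.

### 2.1. Laplace characters for factorial tails.

Fix a real $\nu$ and put $\gamma_k=k!\,(k+1)^\nu$. Since $\binom kj\ge(k/j)^j$, for each fixed integer $m\ge0$ we have
$$\gamma_j\gamma_{k-j}\le C\,\gamma_k\,k^{-m}(2/3)^j,\qquad m\le j\le k/2. \tag{2.1.1}$$

**Definition.** *The Laplace character of order $m$ of a sequence $r$ is the operator which maps a sequence $a$ to $\big(\sum_{j\le m}r_ja_{k-j}\big)_k$.*

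In a noncommutative algebra, a character acts on each side of the large factor, as in the next result. We write $\star$ for the convolution of sequences.

**Proposition 2.1.1.** *Let $(a_k)_{k\ge1}$ belong to a unital Banach algebra, with $\|a_k\|\le M\gamma_k\rho^k$. Let $r=\sum_{p\ge0}a^{\star p}$ be its renewal sequence. For $k>2m$,*
$$\Big\|r_k-\sum_{i+j\le m}r_i\,a_{k-i-j}\,r_j\Big\|\le C\gamma_k\rho^kk^{-m-1},$$
*where $C$ depends only on $M$, $m$ and $\nu$.*

**Proof.** We may take $\rho=1$. The equation $r_k=a_k+\sum_{0<j<k}a_jr_{k-j}$ and (2.1.1) give
$$\|r_k\|/\gamma_k\le M+(C/k)\max_{j<k}\|r_j\|/\gamma_j .$$
Hence $\|r_k\|\le C\gamma_k$.

In each composition of $k$, single out the part at which the partial sums first reach $k/2$. This yields
$$r_k=\sum_{i<k/2,\ j\le k/2}r_i\,a_{k-i-j}\,r_j .$$
Group the terms according to $l=i+j$, and note that $\sum_{i+j=l}\gamma_i\gamma_j\le C\gamma_l$. By (2.1.1), the terms with $m<l<k-m$ contribute $O(\gamma_kk^{-m-1})$. There are boundedly many terms with $l\ge k-m$. In those, $i$ and $j$ are at least $k/2-m$, so they are $O(\gamma_k(2/3)^{k/2})$. ∎

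From now on, $\nu=-3/2$ unless stated otherwise. Thus $\gamma_k\asymp\Gamma(k-\frac12)\asymp(k/e)^k/k$ for $k\ge1$. Our second result deals with random weights. Series in $\hbar$ are formal.

**Proposition 2.1.2.** *Let $(P_k)_{k\ge1}$ be complex random variables such that*
$$|P_k|\le M\gamma_k\rho^k\sum_{n\le k+2}\frac{Y^n}{n!}, \tag{2.1.2}$$
*where $Y\ge0$ and $\|Y\|_{L^q}\le M\sqrt q$ for all $q\ge1$. Then*
$$[\hbar^k]\log E\exp\sum_{j\ge1}P_j\hbar^j=EP_k+O(\gamma_k\rho^k/k),$$
*with a constant depending only on $M$.*

**Proof.** Take $\rho=1$. Since $\|Y^n\|_{L^{2q}}\le(M\sqrt{2qn})^n$, we have $\|P_j\|_{L^{2q}}\le C\gamma_jq^{j/2+1}$ for $q\ge1$. If $k_1+\dots+k_p=k$, Hölder's inequality with exponents $2k/k_i$ gives
$$\|P_{k_1}\cdots P_{k_p}\|_{L^2}\le\Big(\frac ke\Big)^k\prod_{i\le p}\frac{Ck}{k_i^2}\Big(\frac{k_i}k\Big)^{k_i/2}.$$
For $1\le j\le k/2$, the number $(j/k)^j$ is at most $2^{-j}$. By convexity of its logarithm, it is also at most $2/k$. So $(j/k)^{j/2}\le(2/k)^{1/4}2^{-j/4}$.

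Let $W_k$ be the coefficient of $\hbar^k$ in the exponential. It is the sum of the above products, weighted by $1/p!$. Let $W_k'$ be the contribution of the compositions with no part exceeding $k/2$. At most one part can exceed $k/2$, so summation gives
$$\|W_k'\|_{L^2}\le C\gamma_k2^{-k/4}e^{Ck^{3/4}},\qquad\|W_k\|_{L^2}\le C\gamma_ke^{Ck^{3/4}}.$$
Moreover, $W_k=\sum_{j<k/2}W_jP_{k-j}+W_k'$. The Cauchy–Schwarz inequality and (2.1.1) now yield, for $k>2m$,
$$EW_k=E\sum_{j\le m}W_jP_{k-j}+O(\gamma_kk^{-m-1}).$$

Take $m=0$. In particular, $a_k=|EW_k|$ is $O(\gamma_k)$. The coefficient of the logarithm differs from $EW_k$ by at most $\sum_{p\ge2}(a^{\star p})_k$. This is $O(\gamma_k/k)$ by Proposition 2.1.1. ∎

### 2.2. The singular point and its action.

Write $\Phi=\Phi_0$. This series converges in a left half plane, and Kontsevich's recursion reads $D\Phi'''=Q$, where
$$D=27+2\Phi'-3\Phi'',\qquad Q=6\Phi-33\Phi'+54\Phi''+\Phi''^2$$
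(Di Francesco and Itzykson, 1995). Let $x_0$ be the abscissa of convergence, and set $\sigma=\sqrt{x_0-x}$. The next lemma is essentially in the genus $0$ works cited above.

**Lemma 2.2.1.** *The number $x_0$ is finite, $\Phi''(x_0)\le27$, and $Q_0=Q(x_0)$ is positive. The functions $\Phi,\Phi',\Phi''$ are holomorphic in $\sigma$ near $0$, and $D\sim\sqrt{6Q_0}\,\sigma$. For small $\delta>0$, they extend holomorphically, with $D\neq0$, to*
$$\Omega=\{\operatorname{Re}x<x_0+2\delta\}\setminus\big([x_0,\infty)+2\pi i\mathbb Z\big).$$

**Proof.** Both $Q$ and $\Phi'''$ have positive coefficients. Hence
$$D=27-\sum_d(3d^2-2d)\,n_{0,d}\,e^{dx}$$
is positive for real $x<x_0$. This proves the first sentence.

The differential equation continues $\Phi$ through any point of the line $\operatorname{Re}x=x_0$ where $D\ne0$. By Pringsheim's theorem, $D(x_0)=0$. Since $n_{0,1}>0$, there is no other zero of $D$ in the closed half plane, modulo $2\pi i$.

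Finally, take $D$ as the independent variable. We have
$$\frac{dx}{dD}=\frac{D}{2D\Phi''-3Q},\qquad\frac{d\Phi''}{dD}=\frac{Q}{2D\Phi''-3Q}. \tag{2.2.1}$$
So $(x,\Phi,\Phi',\Phi'')$ solves a system which is holomorphic at $D=0$, and $x_0-x\sim D^2/(6Q_0)$. ∎

Let $e_0,e_1,e_2$ be the classes of the plane, a line and a point. Their pairing is $\eta(e_i,e_j)=\delta_{i+j,2}$. The genus $0$ potential and the Euler field are
$$\tfrac12(y_0^2y_2+y_0y_1^2)+y_2^{-1}\Phi(y_1+3\log y_2),\qquad y_0e_0+3e_1-y_2e_2.$$
We work at $y=(0,x,1)$. There, quantum multiplication by the Euler field is the $\eta$-symmetric operator
$$U=\begin{pmatrix}0&p_2&p_3\\3&p_1&p_2\\-1&3&0\end{pmatrix},\qquad\begin{aligned}p_1&=\Phi'',\\p_2&=6\Phi''-2\Phi',\\p_3&=27\Phi''-27\Phi'+6\Phi.\end{aligned}$$
With $K(u)=u^2+9u+p_3-3p_2$, a direct calculation gives
$$\det(e_0,Ue_0,U^2e_0)=D,\qquad K(U)e_0=De_1. \tag{2.2.2}$$

**Lemma 2.2.2.** *The eigenvalues of $U$ are distinct on $\Omega$, and on a disc $|\sigma|\le\sigma_0$ including its center.*

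**Proof.** As $x\to-\infty$, we have $\det U\sim27e^x$, and the other nonleading coefficients of the characteristic polynomial are $O(e^x)$. So the discriminant $\Delta$ is not identically $0$.

Where they are distinct, the eigenvalues $u_a$ are canonical coordinates (Dubrovin, 1996). Thus $du_a/dx$ is the corresponding eigenvalue of the multiplication by $e_1$, which is $K(u_a)/D$ by (2.2.2). It follows that
$$d\Delta=(4\Phi''+54)\,\Delta\,dx/D .$$
The form $dx/D$ is holomorphic on $\Omega$, and also in $\sigma$ near $0$. A nonzero solution of this linear equation cannot vanish. ∎

Let $f_1,f_2,f_3$ be $\eta$-orthonormal eigenvectors, chosen holomorphically, and put $\psi_a=\eta(f_a,e_0)$. By (2.2.2), $\psi_1\psi_2\psi_3/D$ is holomorphic and does not vanish. Hence no $\psi_a$ vanishes where $D\ne0$, and exactly one vanishes at $\sigma=0$. At that point, one checks that we may take
$$f_1=3e_0+e_1,\quad u_1=u_*:=\Phi''(x_0)+9,\quad\text{with}\quad p_2=3u_*,\quad K(u_*)=u_*^2+p_3=Q_0 .$$
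Pairing (2.2.2) with $f_1$ gives
$$\psi_1=D\,\eta(f_1,e_1)/K(u_1)\sim\sqrt{6/Q_0}\;\sigma. \tag{2.2.3}$$

Let $\mu=\operatorname{diag}(-1,0,1)$ in the basis $(e_i)$. Givental's series $R(z)=\sum R_kz^k$ is determined by
$$R_0=\mathrm{Id},\qquad[R_{k+1},U]=(k+\mu)R_k .$$
In the basis $(f_a)$, it satisfies $R(z)^{-1}=R(-z)^{\mathsf t}$, and $\mu$ is skew. The equation of rank $k$ gives the off-diagonal entries of $R_{k+1}$, and that of rank $k+1$ then gives its diagonal. Thus the $R_k$ are holomorphic wherever the $u_a$ are distinct, and $\|R_k\|\le C^kk!$ locally uniformly.

We encode a sequence $(s_k)_{k\ge0}$ by the odd series
$$S(z)=\sum_{k\ge0}s_k\frac{z^{2k+1}}{(2k+1)!!}. \tag{2.2.4}$$
Let $\mathcal E_r$ be the Banach space of such series with norm $\|S\|_r=\sum|s_k|r^{2k+1}/(2k+1)!!$. Define $S_a$ by
$$s_0=0,\qquad s_{k+1}=(-1)^k\eta(R_kf_a,e_0).$$
Locally, $S_a$ is a holomorphic function of the parameter with values in some $\mathcal E_r$.

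We look at $S_1$ more closely. Write $R_kf_1=\sum_iv_{k,i}e_i$, so that $s_{k+1}=(-1)^kv_{k,2}$. We have $(u_1-U)R_{k+1}f_1=(k+\mu)R_kf_1$. Combining the first and last coordinates of this equation gives
$$(p_2-3u_1)v_{k+1,1}+(u_1^2+p_3)v_{k+1,2}=(k+1)u_1v_{k,2}-(k-1)v_{k,0}. \tag{2.2.5}$$
In particular, $J=-s_2$ equals $3/Q_0$ at $\sigma=0$.

Put $w=\sqrt{3\psi_1/J}$ and $\epsilon=\psi_1w^3$. The series $\tilde S(z)=S_1(wz)/\epsilon$ is holomorphic in $\sigma$ with values in $\mathcal E_2$, and
$$\tilde S=S_*+O(\sigma),\qquad S_*(z)=\frac{z^3}3-\frac{z^5}5. \tag{2.2.6}$$
So $\tilde S$ has a unique critical point $z_*$ near $1$.

**Definition.** *The action is the critical value $A=2S_1(wz_*)$.*

Its square is holomorphic in $\sigma$, real for real $\sigma$, and has a zero of order $5$. Write
$$A^2=A_0\,\sigma^5e^{-\lambda(\sigma)},\qquad\lambda(0)=0.$$
For small $\theta$, the function
$$f_\theta(\omega)=\tfrac52\omega^2-5\log\omega+\lambda(\theta\omega)$$
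has a unique critical point $\omega_\theta$ near $1$. We set $\varphi(\theta)=f_\theta(\omega_\theta)-5/2$. This function is analytic and vanishes at $0$.

### 2.3. Asymptotic formula for the number of curves.

We write $\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_g$ for Witten's intersection numbers of cotangent classes on $\overline{\mathcal M}_{g,n}$. For $g\ge2$, set
$$c_g=\frac{\langle\tau_2^{3g-3}\rangle_g}{(3g-3)!}\Big(\frac3{32\,Q_0}\Big)^{(g-1)/2},\qquad a_g=\frac{c_g}{\Gamma\big(\frac{5g-5}2\big)} .$$
These numbers are positive, and the Painlevé I recursion computes them (Itzykson and Zuber, 1992; Manin and Zograf, 2000, Remark 6.2).

**Theorem 2.3.1.** *There exist $\varepsilon>0$ and a function $B$, analytic near $0$ with $B(0)=1$, such that uniformly for $2\le g\le\varepsilon d$,*
$$\frac{N_{g,d}}{(3d-1+g)!}=a_g\,e^{-dx_0}\,d^{(5g-7)/2}\;B(\theta)\,e^{(g-1)\varphi(\theta)}\Big(1+O\Big(\frac1{\sqrt{gd}}\Big)\Big),$$
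*where $\theta=\sqrt{5(g-1)/(2d)}$.*

Fixing $g$, and adding the two known cases, we obtain the following.

**Corollary 2.3.2.** *Conjecture (1.1.1) holds in every genus.*

**Remark.** The relative error tends to $0$ with $d$, whether or not the genus tends to infinity. So the theorem gives an equivalent along every sequence in its range.

## 3. Implementing the formula.

### 3.1. How large may the genus be in (1.1.1)?

The answer depends on the first Taylor coefficient of $\varphi$.

**Corollary 3.1.1.** *Let $\kappa=\sqrt{15/Q_0}\,(5-2u_*/63)$. Then $\kappa>0$, and for $2\le g=o(\sqrt d)$,*
$$n_{g,d}\sim a_g\,e^{-dx_0}\,d^{(5g-7)/2}\exp\big(-\kappa\sqrt{g^3/d}\,\big).$$
*If $\varepsilon$ is small enough and $2\le g\le\varepsilon d$, then (1.1.1) holds if and only if $g=o(d^{1/3})$.*

**Proof.** Write $u=u_*$ and $t=D/Q_0$. We expand to first order in $t$.

At $D=0$, equation (2.2.1) shows that $\Phi$ and $\Phi'$ are stationary in $D$. The derivatives of $p_1,p_2,p_3,u_1$ with respect to $D$ are $-\frac13,-1,-3,-\frac13$. Therefore
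$$3Q-2D\Phi''=3Q_0\Big(1-\frac{4u+18}3t+\cdots\Big),\qquad K(u_1)=Q_0\Big(1-\frac{2u+18}3t+\cdots\Big).$$
The normalization of $f_1$ and the last coordinate of $Uf_1=u_1f_1$ give
$$f_1=(3-(u+9)t)\,e_0+(1-3t)\,e_1+t\,e_2+O(t^2).$$
Hence, by (2.2.1) and (2.2.3),
$$\sqrt{6/Q_0}\,\sigma=t\Big(1+\frac{4u+18}9t+\cdots\Big),\qquad\psi_1=t\Big(1+\frac{2u+9}3t+\cdots\Big).$$

The vector $(1+\mu)R_1f_1$ lies in the range of $u_1-U$, so it is orthogonal to $f_1$. At $t=0$ this gives $v_{1,1}=-6v_{1,2}=-18/Q_0$. Equation (2.2.5) with $k=0$ and $k=1$ then yields
$$J=\frac3{Q_0}\Big(1+\frac{2u}3t+\cdots\Big),\qquad s_3=\frac{6u}{Q_0^2}+O(t).$$

Finally,
$$A=\frac4{15}\,\psi_1w^3\Big(1+\frac{9\psi_1s_3}{14J^2}+O(t^2)\Big).$$
So $A^2/\sigma^5$ is proportional to
$$1+\Big(\frac{5(2u+9)}9-2u+\frac{6u}7\Big)t+\cdots=1+\Big(5-\frac{2u}{63}\Big)t+\cdots .$$
Thus $\varphi'(0)=\lambda'(0)=-\sqrt{6/Q_0}\,(5-2u/63)$. This is negative, since $u\le36$ by Lemma 2.2.1.

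The first formula now follows from Theorem 2.3.1. For the last assertion, note that $B(\theta)e^{(g-1)\varphi(\theta)}\le e^{C\theta-cg\theta}$ for small $\theta$. This stays away from $1$ when $d\to\infty$ and $g^3/d$ stays away from $0$. ∎

### 3.2. Some open questions.

We have not computed a value for $\varepsilon$. The argument is local at $x_0$ and does not cover large values of $g/d$. It would be interesting to know whether the analytic continuation of $\varphi$ governs every fixed ratio $g/d$.

## 4. Proof in the case of a point.

Let $\mathcal F_g(t)=\langle\exp\sum t_k\tau_k\rangle_g$ be Witten's free energy. We estimate it for large $g$. The estimate is of the same nature as those of Liu and Xu (2026) and Wang et al. (2026) for Weil–Petersson volumes. We need it on an open set of complex parameters, so we prove it in that form.

Put $s_k=\delta_{k,1}-t_k$, and view $\mathcal F_g$ as a function of the series (2.2.4). Suppose that $s_0=0\ne s_1$ and $2g-2+n>0$. By the dilaton equation, the Taylor term of order $n$ in the direction $\xi$ is the finite sum
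$$F_{g,n}(S;\xi)=\sum_{m\ge0}\frac{(-1)^{n+m}}{n!\,m!}\,s_1^{2-2g-n-m}\Big\langle\Big(\sum_{k\ge0}\xi_k\tau_k\Big)^n\Big(\sum_{k\ge2}s_k\tau_k\Big)^m\Big\rangle_g .$$
Two *scaling rules* follow. This term is homogeneous of degree $2-2g-n$ in $S$. By the dimension constraint, it is unchanged when $z$ is multiplied by the same constant in $S$ and $\xi$.

### 4.1. Reduction to a renewal equation.

Define the Airy series $\alpha(y)=\sum_{k\ge0}\alpha_ky^k$ and $\beta(y)=\sum_{k\ge0}\beta_ky^k$ by
$$\alpha_k=\frac{\Gamma(k+\frac16)\Gamma(k+\frac56)}{2\pi\,2^kk!},\qquad\beta_k=\frac{1+6k}{1-6k}\,\alpha_k .$$
Comparing coefficients, one checks that $\hat\alpha=e^y\alpha(1/y)$ and $\hat\beta=e^y\beta(1/y)$ satisfy
$$\hat\alpha'=\hat\beta+\hat\alpha/(6y),\qquad\hat\beta'=\hat\alpha-\hat\beta/(6y). \tag{4.1.1}$$

Let $Z=\exp\sum_g\mathcal F_g$. Let $Z_+$ be obtained from $Z$ by adding $(2k-1)!!\,z^{-2k-1}$ to each $t_k$, and put $\vartheta=z^3/3-S$. We use the theorem of Kontsevich (1992) in the form of Kac and Schwarz (1991), with the normalization of Bertola, Dubrovin and Yang (2016):

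*Every Taylor coefficient in $t$ of $e^{-\vartheta}Z_+$ belongs to $\mathbb C[z^2]\,\alpha(3/z^3)+\mathbb C[z^2]\,z\beta(3/z^3)$.*

Let $\Pi$ be the projection on the nonnegative powers of $z$, and let $\operatorname{Res}$ be the coefficient of $z^{-1}$. Define
$$T_jf=S^{-j}(\alpha_jf_{\rm even}+\beta_jf_{\rm odd}).$$
Let $r$ be the renewal sequence of the operators $-T_j\Pi$, $j\ge1$. This is a formal version of the recursion for the corrections to an Airy parametrix in Deift et al. (1999).

**Proposition 4.1.1.** *If $s_0=0\ne s_1$, $g\ge1$ and $k=2g-1$, then*
$$\frac{\partial\mathcal F_g}{\partial t_1}=-\frac13\operatorname{Res}\big(2z^2\,r_k(1)+z\,r_k(z)\big).$$

**Proof.** Both sides are polynomials in $1/s_1,s_2,s_3,\dots$, so we may treat $t_1,t_2,\dots$ as formal variables. Write $\partial_i=\partial/\partial t_i$. At $t_0=0$, put
$$\chi_0=Z_+/Z,\qquad\chi_1=(zZ_+-\partial_0Z_+)/Z .$$
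Taylor's formula gives $\Pi\chi_i=z^i$, and also
$$Z\,[z^{-3}]\chi_0=\partial_1Z+\tfrac16\partial_0^3Z,\qquad Z\,[z^{-2}]\chi_1=\partial_1Z-\tfrac13\partial_0^3Z .$$
Consequently,
$$3\,\partial_1\log Z=\operatorname{Res}(2z^2\chi_0+z\chi_1). \tag{4.1.2}$$

Let $\mathcal R=\mathbb C[z^2][[t_1,t_2,\dots]]$ and $\Psi=e^{-\vartheta}\big(\alpha(1/S),\,z\beta(1/S)\big)^{\mathsf t}$. By (4.1.1), for $j\ge1$,
$$\partial_j\Psi=-\frac{z^{2j+1}}{(2j+1)!!}\begin{pmatrix}1/(6S)&1/z\\z&-1/(6S)\end{pmatrix}\Psi .$$
The coefficients of this system belong to $\mathcal R$. By Taylor's formula, $\Psi(t)$ is $\Psi(0)$ multiplied by a matrix over $\mathcal R$ which is the identity at $t=0$, and hence invertible.

The quoted theorem therefore shows that $e^{-\vartheta}\chi_i$ is an $\mathcal R$-linear combination of the entries of $\Psi(t)$. In other words, $\chi_i=\sum_{j\ge0}T_jf$ for some $f$ in $\mathbb C[z][[t]]$. Projecting gives the renewal equation
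$$f+\sum_{j\ge1}\Pi T_jf=z^i .$$

This equation has at most one solution. Indeed, in the difference of two solutions, take a monomial in $t$ of least order, and then the highest power of $z$ in its coefficient. That term cannot cancel, because $T_j$ lowers the degree in $z$ at $t=0$.

Give $z$ weight $1$ and $t_j$ weight $2-2j$. Then $r_k(z^i)$ has weight $i-3k$. So $\sum_k\Pi r_k(z^i)$ belongs to $\mathbb C[z][[t]]$, and it solves the equation. For $k\ge1$, the component of weight $i-3k$ of $\chi_i$ is thus $-(\mathrm{Id}-\Pi)r_k(z^i)$. Since $\partial_1\mathcal F_g$ has weight $6-6g$, the result follows from (4.1.2). ∎

### 4.2. The basic estimate.

From now on, $N=2g-2$. We write $\operatorname{Av}$ for the average over the unit circle.

**Proposition 4.2.1.** *Let $S=z^3h/3$, where $h$ is even, holomorphic near the closed unit disc, and satisfies $h\ne0$ and $|\arg h|\le\pi/3$ on that disc. Put $\rho=\max_{|z|=1}|2S|^{-1}$. For $g\ge2$,*
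$$\Big|\mathcal F_g(S)-\frac{\Gamma(N)}{4\pi}\operatorname{Av}(2S)^{-N}\Big|\le C\,\frac{\Gamma(N)}N\Big(\rho\operatorname{Av}|2S|^{1-N}+\frac{\rho^N}N\Big),$$
*where $C$ is absolute.*

**Proof.** We have $2^j\alpha_j=\Gamma(j)(1+O(1/j))/(2\pi)$ and $\beta_j=-\alpha_j(1+O(1/j))$. So the norm of $T_j\Pi$ on $L^2$ of the circle is at most $C\Gamma(j)\rho^j$. Apply Proposition 2.1.1 with $\nu=-1$, $m=1$ and $k=N+1$:
$$r_k=-T_k\Pi+T_1\Pi T_{k-1}\Pi+T_{k-1}\Pi T_1\Pi+O\big(\Gamma(k)\rho^k/k^2\big).$$
Insert this in Proposition 4.1.1. The first term contributes $\frac13(2\alpha_k+\beta_k)\operatorname{Av}z^3S^{-k}$.

The next two terms contribute $O(\Gamma(N)\rho\operatorname{Av}|2S|^{-N})$. For the second term, the residue involves boundedly many products of a Fourier coefficient of $1/S$ and one of $S^{-N}$. For the third, $\Pi(z^i/S)$ is $O(\rho)$ on the circle, since $\Pi$ removes at most two monomials. Hence
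$$\partial_1\mathcal F_g=\frac{\Gamma(N+1)}{6\pi}\operatorname{Av}z^3(2S)^{-N-1}+O\Big(\Gamma(N)\Big(\rho\operatorname{Av}|2S|^{-N}+\frac{\rho^{N+1}}N\Big)\Big).$$

Replace $h$ by $h+y$ and integrate over $y>0$. The left hand side gives $\mathcal F_g(S)$, because $\mathcal F_g$ tends to $0$ as $s_1$ tends to infinity. The main term integrates to the one stated. For the remainder, use $|h+y|\ge|h|+y/2$, which gains a factor of order $1/N$. ∎

### 4.3. Uniformity in the parameters.

We now allow $s_0\ne0$. Let $S$ be close to $z^3/3$ or to $S_*$ in $\mathcal E_2$. The function $X(v)=\sum s_kv^k/k!$ is holomorphic on the unit disc, and it has a unique zero $v$ near $0$. Let $\hat S$ be the series with coefficients $X^{(k)}(v)$.

The inequality $(2k+2j+1)!!/(2k+1)!!\le3^j(k+j)!/k!$ shows that $\|\hat S\|_{3/2}\le\|S\|_2$ when $|v|\le1/2$. Thus $S\mapsto\hat S$ is holomorphic with values in $\mathcal E_{3/2}$. The genus expansion of Itzykson and Zuber (1992) reads
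$$\mathcal F_0=\tfrac12\int_0^vX^2,\qquad\mathcal F_1=-\tfrac1{24}\log X'(v),\qquad\mathcal F_g(S)=\mathcal F_g(\hat S)\quad(g\ge2).$$
So all the $\mathcal F_g$ are holomorphic on fixed balls around $z^3/3$ and $S_*$. Their Taylor terms at points with $s_0=0$ are the $F_{g,n}$.

**Theorem 4.3.1.** *Uniformly on a ball of $\mathcal E_2$ centered at $S_*$, for $g\ge2$,*
$$\mathcal F_g(S)=\Gamma(N-\tfrac12)\,\mathsf A(S)^{-N}\big(b(S)+O(1/N)\big).$$
*Here $\mathsf A(S)=2\hat S(z_*)$, where $z_*$ is the critical point of $\hat S$ near $1$. The functions $\mathsf A$ and $b$ are holomorphic, and bounded away from $0$ and infinity.*

**Proof.** By the scaling rules, we may apply Proposition 4.2.1 to $\hat S(z_*z)$. Its function $h$ is close to $1-\frac35z^2$, so the hypothesis holds.

For $|\phi|\le\pi/2$, consider
$$\phi^{-2}\log\big(\hat S(z_*e^{i\phi})/\hat S(z_*)\big).$$
It is holomorphic in $\phi$ and $S$, because $z_*$ is critical. Its real part is positive at $S=S_*$, and hence is at least some $c>0$ on a small ball.

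Thus $\rho=1/|\mathsf A|$, and Laplace's method applies uniformly. Since $N$ is even, the points $\pm1$ contribute equally. The main average equals $4\pi\mathsf A^{-N}N^{-1/2}(b+O(1/N))$, with $b$ holomorphic and nonzero. The average in the remainder is $O(|\mathsf A|^{-N}N^{-1/2})$. ∎

We collect the Taylor terms by setting, for $k\ge1$,
$$P_k(S;\xi)=\sum_{2g-2+n=k}F_{g,n}(S;\xi).$$

**Lemma 4.3.2.** *(i) For $S$ near $S_*$ in $\mathcal E_2$ with $s_0=0$, the bound (2.1.2) holds uniformly for $P_k(S;\xi)$, with $\rho=1/|\mathsf A(S)|$ and $Y=C\|\xi\|_2$. Moreover, for even $k$,*
$$P_k(S;\xi)=\Gamma(k-\tfrac12)\,\mathsf A^{-k}\Big(b\cosh\big(d\mathsf A(\xi)\big)+O(e^Y/k)\Big).$$

*(ii) On a compact set of series of $\mathcal E_r$ with $s_0=0\ne s_1$, the bound (2.1.2) holds uniformly with $\rho=C$ and $Y=C\|\xi\|_r$.*

**Proof.** (i) Since $F_{g,n}$ is homogeneous of degree $n$ in $\xi$, we estimate it for $\|\xi\|_2=1$. Let $k=N+n$.

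For $g\ge2$ and $n\ge1$, apply Cauchy's inequality to $y\mapsto\mathcal F_g(S+y\xi)$ on the circle $|y|=cn/k$. On that circle, $|\mathsf A(S+y\xi)|^{-N}\le C^n|\mathsf A(S)|^{-N}$. Moreover, $k!/(k-n)!\ge(k/e)^n$ implies $\Gamma(N-\frac12)k^n\le C^n\Gamma(k-\frac12)$. Therefore
$$|F_{g,n}|\le C^{n+1}\gamma_k|\mathsf A|^{-k}/n! . \tag{4.3.1}$$
This also holds for $n=0$, by Theorem 4.3.1. It holds for $g\le1$ because then $|F_{g,n}|\le C^n$ and $k\le n\le k+2$. Summing over $n$ gives (2.1.2).

Next, suppose that $1\le n<\sqrt k$. On the same circle,
$$\mathcal F_g(S+y\xi)=\Gamma(N-\tfrac12)\,\mathsf A^{-N}e^{-Ny\,d\mathsf A(\xi)/\mathsf A}\big(b+O(n^2/k)\big).$$
Also $\Gamma(N-\frac12)N^n=\Gamma(k-\frac12)(1+O(n^2/k))$. Cauchy's formula gives
$$F_{g,n}=\frac{\Gamma(k-\frac12)\,\mathsf A^{-k}}{n!}\Big(b\,\big(-d\mathsf A(\xi)\big)^n+O(C^n/k)\Big).$$
For $n=0$, this is Theorem 4.3.1. For $n\ge\sqrt k$, it follows from (4.3.1) after enlarging $C$, with the convention $F_{g,n}=0$ for $g<0$. Summing over even $n$ proves (i).

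(ii) By the scaling rules, we may assume that $S$ is as close to $z^3/3$ in $\mathcal E_2$ as we wish. On a ball around that series, Proposition 4.2.1 gives $|\mathcal F_g|\le C\Gamma(N-\frac12)3^N$. The proof of (4.3.1) then applies, with $3$ in place of $1/|\mathsf A|$. ∎

## 5. Removing the restriction on the target.

We now pass from the point to the plane. We apply the estimates of section 4 conditionally on some Gaussian weights, and then take the expectation.

### 5.1. Givental's formula as a randomly weighted sum.

In the basis $(f_a)$, define
$$\sum_{k,l\ge0}V_{k,l}\,z^kz'^{\,l}=\frac{\mathrm{Id}-R(z)^{-1}\big(R(z')^{-1}\big)^{\mathsf t}}{z+z'} .$$
Let $(\xi^a_k)$ be centered, jointly Gaussian, complex random variables with $E\,\xi_k^a\xi_l^b=V_{k,l}^{ab}$. Encode $\xi^a$ as in (2.2.4). The theorem of Givental (2001) and Teleman (2012) states that
$$\sum_{g\ge2}\hbar^{2g-2}\Phi_g(x)=\log E\exp\sum_{k\ge1}\hbar^k\sum_{a=1}^3P_k(S_a;\xi^a). \tag{5.1.1}$$

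Indeed, by Wick's formula, the right hand side is the usual sum over connected stable graphs. It has edge term $V$, translation $z(\mathrm{Id}-R(z)^{-1})e_0$ and vertex factor $\psi_a^{2-2g-n}$. These are the conventions of Pandharipande, Pixton and Zvonkine (2015). The identity holds analytically for $\operatorname{Re}x$ sufficiently negative; see Coates and Iritani (2015) for convergence.

For each $g$, the graph sum is a polynomial in the $1/\psi_a$, the $\psi_a$ and the entries of the $R_k$. It therefore continues $\Phi_g$ to $\Omega$ and to $0<|\sigma|\le\sigma_0$.

We construct the weights so that their size is under control. Locally uniformly, including at $\sigma=0$,
$$\|V_{k,l}\|\le C^{k+l+1}(k+l+1)! .$$
Index the weights by $i=(a,k)$, and put $\ell_i=L^{k+1}k!$. If $L$ is large, then $\sum_j|V_{ij}|/\ell_j\le\ell_i$. Take independent standard complex Gaussian variables $\zeta_i$, so that $E\zeta_i^2=0$ and $E|\zeta_i|^2=1$. Set
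$$\xi_i=\ell_i\zeta_i+\tfrac12\sum_jV_{ij}\,\overline{\zeta_j}/\ell_j .$$
Since $V$ is symmetric, these variables have the required covariance. Also $\|\xi_i\|_{L^q}\le C\ell_i\sqrt q$. For small $r$, Minkowski's inequality gives
$$\big\|\,\|\xi^a\|_r\,\big\|_{L^q}\le C\sqrt q,\qquad q\ge1. \tag{5.1.2}$$

Lemma 4.3.2(ii) and Proposition 2.1.2 now show that, on compact sets of parameters where $D\neq0$,
$$|\Phi_g|\le C^g(2g)! . \tag{5.1.3}$$

### 5.2. Expansion near the singular point.

**Proposition 5.2.1.** *If $\sigma_0$ is small enough, there is a holomorphic function $H$ with $H(0)=1$ such that, uniformly for $g\ge2$ and $0<|\sigma|\le\sigma_0$,*
$$\Phi_g=c_g\,\sigma^{5-5g}\,e^{(g-1)\lambda(\sigma)}\big(H(\sigma)+O(|\sigma|/g)\big).$$
*Moreover, $c_g\ge C^{-g}(2g)!$.*

**Proof.** Put $\tilde\xi(z)=\xi^1(wz)$. The scaling rules give
$$P_k(S_1;\xi^1)=\epsilon^{-k}P_k(\tilde S;\tilde\xi).$$
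We also have $A=\epsilon\,\mathsf A(\tilde S)$ and $\|\tilde\xi\|_2\le C|w|\,\|\xi^1\|_r$.

By (2.2.6) and Lemma 4.3.2(i), this term satisfies (2.1.2) with $\rho=1/|A|$, uniformly in $\sigma$. Since $\psi_2$ and $\psi_3$ do not vanish, the other two terms satisfy it with a fixed $\rho$. That value is less than $1/|2A|$ when $\sigma_0$ is small.

In view of (5.1.2), Proposition 2.1.2 applies to (5.1.1). Together with Lemma 4.3.2(i), it gives, uniformly in $\sigma$,
$$G_g(\sigma):=\frac{\Phi_g\,A^N}{\Gamma(N-\frac12)}=G(\sigma)+O(1/g),\qquad G=b(\tilde S)\,E\cosh\big(d\mathsf A(\tilde\xi)\big).$$
The $G_g$ are holomorphic and bounded on the punctured disc. So they extend to the disc, as does their uniform limit $G$. Since $\tilde\xi$ tends to $0$ with $\sigma$, we have $G(0)=b(S_*)\ne0$.

Now fix $g$ and let $\sigma$ tend to $0$. For each $k$, the variable $\epsilon^k\sum_aP_k(S_a;\xi^a)$ tends to the constant $P_k(S_*;0)$ in every $L^q$. By (5.1.1),
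$$\epsilon^N\Phi_g\to\mathcal F_g(S_*)=3^{3g-3}\,\frac{\langle\tau_2^{3g-3}\rangle_g}{(3g-3)!} .$$
Since $27/\epsilon^2=J^3/\psi_1^5\sim\sqrt{3/(32Q_0)}\;\sigma^{-5}$, this means that $\Phi_g\sim c_g\sigma^{5-5g}$.

Thus $G_g(0)=c_gA_0^{g-1}/\Gamma(N-\frac12)$. These numbers are nonzero and have a nonzero limit, so they are bounded away from $0$. This proves the lower bound on $c_g$.

Finally, Schwarz's lemma applied to $G_g-G$ gives
$$G_g(\sigma)-G_g(0)=G(\sigma)-G(0)+O(|\sigma|/g).$$
Divide by $G_g(0)=G(0)+O(1/g)$, and take $H=G/G(0)$. ∎

## 6. Returning to the coefficients.

We now prove Theorem 2.3.1. Take $\delta<\sigma_0^2/4$ in Lemma 2.2.1. Write $m=g-1$, so that $d\theta^2=5m/2$. For $x_1$ sufficiently negative,
$$n_{g,d}=\frac1{2\pi i}\int_{x_1-i\pi}^{x_1+i\pi}\Phi_g(x)\,e^{-dx}\,dx .$$
By periodicity, we may move the path within $\Omega$. The new path follows the line $\operatorname{Re}x=x_0+\delta$, except that it goes around the slit along the parabolic arc
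$$x=x_0-\theta^2\omega^2,\qquad\omega=\omega_\theta+iy,\qquad y^2\le\omega_\theta^2+\delta/\theta^2 .$$
For small $\varepsilon$, we have $|\sigma|\le\sigma_0/2$ on this arc.

By Proposition 5.2.1, the arc contributes
$$\frac{c_g\,\theta^{2-5m}}\pi\,e^{-dx_0+mf_\theta(\omega_\theta)}\int\omega\big(H(\theta\omega)+O(\theta|\omega|/m)\big)\,e^{m(f_\theta(\omega)-f_\theta(\omega_\theta))}\,dy. \tag{6.1}$$
Let $I(\theta,y)$ be the integrand without its remainder. Since $\lambda$ is real on the real axis and $|\omega|\ge\omega_\theta$,
$$\operatorname{Re}f_\theta(\omega)-f_\theta(\omega_\theta)\le-\tfrac52y^2+C\theta^2y^2\le-2y^2 .$$
Hence the remainder in (6.1) integrates to $O(\theta m^{-3/2})$.

On the part $|y|\ge1$ of the arc, we have
$$|\partial_\theta I|\le Cm(1+|y|)^2e^{-2my^2},$$
and the same bound holds for all smaller nonnegative $\theta$. So we may replace $I(\theta,y)$ by $I(0,y)$ there, and then extend that integral to all $|y|\ge1$. The cost is again $O(\theta m^{-3/2})$.

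The integral of $I$ over $|y|\le1$ is holomorphic for small complex $\theta$. Laplace's method gives, uniformly in such $\theta$,
$$\sqrt{5m/\pi}\int_{-1}^1I(\theta,y)\,dy=B(\theta)+O(1/m),\qquad B(\theta)=\omega_\theta\,H(\theta\omega_\theta)\sqrt{10/f_\theta''(\omega_\theta)} .$$
Note that $B(0)=1$. By Schwarz's lemma, the remainder differs from its value at $\theta=0$ by $O(\theta/m)$.

Let $\mathcal I$ be the integral in (6.1), and let $\mathcal I_0=\int_{\mathbb R}I(0,y)\,dy$. We have shown that
$$\sqrt{5m/\pi}\,(\mathcal I-\mathcal I_0)=B(\theta)-1+O(\theta/m),\qquad\sqrt{5m/\pi}\;\mathcal I_0=1+O(1/m).$$
Hankel's formula for the gamma function gives
$$\frac{\theta^{2-5m}}\pi\,e^{5m/2}\,\mathcal I_0=\frac{d^{5m/2-1}}{\Gamma(5m/2)} .$$
In particular, $\mathcal I_0$ is positive for every $m\ge1$, so $\sqrt m\,\mathcal I_0$ is bounded away from $0$. Thus $\mathcal I/\mathcal I_0=B(\theta)+O(\theta/m)$, and (6.1) equals
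$$a_g\,e^{-dx_0}\,d^{(5g-7)/2}\,e^{m\varphi(\theta)}\big(B(\theta)+O(\theta/m)\big).$$

It remains to bound the straight parts of the path. By (5.1.3), they contribute at most $C^g(2g)!\,e^{-d(x_0+\delta)}$. By the lower bound on $c_g$, the modulus of (6.1) is at least $C^{-g}(2g)!\,e^{-dx_0}$. The ratio is at most $e^{-\delta d/2}$ when $g\le\varepsilon d$ and $\varepsilon$ is small. Since $\theta/m$ is of order $(gd)^{-1/2}$, Theorem 2.3.1 follows. ∎
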